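\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Tame uniformization of affine curves]{Tame uniformization of affine curves over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

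\maketitle

\noindent{\sc R\'esum\'e.}
Soit $p$ un nombre premier impair. Tous les ouverts assez petits de toutes les courbes lisses sur $\overline{\F}_p$ ont le m\^eme rev\^etement universel mod\'er\'e, qui est aussi celui de toute courbe affine de genre un. Ses automorphismes agissent transitivement sur ses points ferm\'es. On en d\'eduit que toute courbe affine hyperbolique admet un rev\^etement mod\'er\'e qui est fini sur une courbe affine donn\'ee.

\medskip

\noindent{\sc Abstract.}
Let $p$ be an odd prime. We show that all sufficiently small open subsets of all smooth curves over $\overline{\F}_p$ have the same tame universal cover, which is also that of every affine curve of genus one. Its automorphisms act transitively on its closed points. We deduce the tame affine analogue of the Bogomolov--Tschinkel conjecture, with finite morphisms: every affine hyperbolic curve has a tame cover which is finite over any given affine curve.

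\bigskip
\section{Introduction}

This paper proves a uniformization theorem for algebraic curves in positive characteristic. Every hyperbolic Riemann surface is covered by the upper half plane, and the upper half plane is homogeneous. Neither fact survives when the universal cover is replaced by the limit of the finite \'etale covers. Two curves have the same limit exactly when they have a common finite \'etale cover, and in characteristic $0$ a hyperbolic curve shares such a cover with only finitely many curves of each type $(g,n)$ \cite{Mo}. The proof of this finiteness uses the arithmeticity theorem of Margulis. It leaves open what happens over $k=\overline{\F}_p$.

There are two questions to ask. Do any two hyperbolic curves over $k$ have a common finite \'etale cover? Less ambitiously, does some finite \'etale cover of the first admit a finite morphism to the second? For projective curves, the latter is the problem of Bogomolov and Tschinkel \cite{BT}. We study both questions for affine curves. Here one should allow only covers which are tame at infinity. These are the covers for which the Euler characteristic is multiplicative, whereas wild covers do not distinguish a hyperbolic curve from the affine line.

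Let $p$ be odd, let $T=\proj^1_k-\{0,1,\infty\}$, and let $\HH$ be the limit of the tame covers of $T$. We show that every smooth projective curve of genus $g$ over $k$ contains $6g+6$ points such that \emph{every} nonempty open subset avoiding them has tame universal cover $\HH$ (Theorem~\ref{small}). The same holds for every affine hyperbolic curve of genus at most one (Corollary~\ref{genusone}). In particular, a single commensurability class contains infinitely many curves of each type $(g,n)$ with $n\geq 6g+6$. Like the upper half plane, $\HH$ is homogeneous (Theorem~\ref{homogeneous}). Finally, the second question has a positive answer for all affine hyperbolic curves (Theorem~\ref{domination}). We do not settle the first question for all affine curves of genus at least two, and we settle neither question for projective curves; see \S\ref{remaining}.

The construction has three steps. (1) Choose an \'etale map $u$ from the curve to $\G_m$. It need not be finite. (2) Multiply $u$ by the $q$th power of a unit $w$, where $q$ is a large power of $p$. The product is still \'etale, but it behaves differently at infinity. (3) Solve $f^q-f=uw^q$. Then $f$ is an \'etale map to $\proj^1-\proj^1(\F_q)$, which is a tame cover of $T$.

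For most $w$, the cover in (3) is wild. We show that on a suitable tame cover there is a $w$ for which it splits at every point at infinity, and for which $f$ is finite and tame. This requires prescribing the leading coefficients of a unit exactly at some of these points, while bounding its poles at all of the others. The approximation theorem which does so is Proposition~\ref{approx}.

\subsection{Relation to earlier work}
Bogomolov and Tschinkel proved that a hyperelliptic curve of genus at least two over $\overline{\F}_p$ has \'etale covers dominating any given curve \cite{BT}. For recent progress on their conjectures over number fields, see \cite{BM}. Krishnamoorthy \cite{Kr} studies the extent to which Mochizuki's theory of correspondences persists in characteristic $p$.

Sa\"idi's tame form of Belyi's theorem \cite{Sa} shows that every curve over $k$ has open subsets which are tame covers of $T$. These are complements of full fibers of a function. The difficulty in Theorem~\ref{small} is that the additional punctures are arbitrary.

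Altering a map by $p$th powers in order to make it finite, while keeping it \'etale, is an idea of Abhyankar \cite{Ab}. It was developed by Kedlaya \cite{Ke}, and by Tamagawa in his solution of unramified Skolem problems \cite{Ta1}. The resulting covers are in general wild.

Lemma~\ref{drinfeld} is Drinfeld's vanishing lemma \cite{Dr}, with essentially the proof given by Mumford \cite{Mu}. Its use to produce units on moduli of shtukas is also known; see Anderson \cite{An} and Ding \cite{Di}. Proposition~\ref{units} is a statement of this kind, and we prove it in the form we need. Lemma~\ref{tamefunction} is a standard dimension count, as in Fulton \cite{Fu}. Our universal covers are the tame analogues of the schemes in \cite[\S 3]{VW}, where the analogue of Proposition~\ref{commensurable} is also noted.

\subsection{Conventions}\label{conventions}
Throughout, $p$ is odd, $k=\overline{\F}_p$, and $q$ and $Q$ are powers of $p$. Curves are smooth and connected over $k$. The smooth compactification of $U$ is $\overline U$, and the points of $\partial U=\overline U-U$ are its \emph{cusps}. A curve of genus $g$ with $n$ cusps is \emph{hyperbolic} if $2g-2+n>0$. A finite separable map of projective curves is \emph{tame} if its ramification indices are prime to $p$. A rational function is tame if the corresponding map to $\proj^1$ is.

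We use without comment that the $k$-points of a Jacobian are torsion, and that $z^q-z=c$ has all of its roots in $k[[t]]$ when $c\in k[[t]]$.

\section{Tame universal covers and their units}

\begin{definition}
A \emph{tame cover} of a curve $U$ is a finite \'etale map of curves $V\to U$ such that $\overline V\to\overline U$ is tame. Two curves are \emph{commensurable} if they have a common tame cover.
\end{definition}

Tame covers are closed under composition. Adjoining an $n$th root of a unit, with $p\nmid n$, gives a tame cover. Every tame extension of $k((t))$ is obtained by adjoining such a root of $t$, so each component of the pullback of a tame cover along a nonconstant map of curves is a tame cover. In particular, commensurability is an equivalence relation.

If $y$ is a cusp of a tame cover $V\to U$, with ramification index $e_y$, we write
$$\nu_y=e_y^{-1}\ord_y .$$
This valuation takes values in $\Z_{(p)}$, and it is unchanged on passing to a further tame cover.

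For $U$ affine, let $\tilde U$ be the limit of the tame covers of $U$ inside a fixed separable closure of $k(U)$. This affine scheme is the \emph{tame universal cover} of $U$. It remembers exactly the commensurability class:

\begin{proposition}\label{commensurable}
Affine curves $U$ and $U'$ are commensurable if and only if $\tilde U$ and $\tilde U'$ are isomorphic $k$-schemes.
\end{proposition}

\begin{proof}
A curve and any of its tame covers have the same tame universal cover. Conversely, identify $\tilde U$ with $\tilde U'$. The finitely generated algebra $\oh(U')$ lies in $\oh(V)$ for some tame cover $V$ of $U$. Then $k(V)$ is a finite extension of $k(U')$ inside $k(\tilde U')$, and $\oh(V)=k(V)\cap\oh(\tilde U')$ is the integral closure of $\oh(U')$ in it. Thus $V$ is a tame cover of $U'$.
\end{proof}

\begin{definition}
Put $\HH=\tilde T$. An affine curve is \emph{uniformizable} if it is commensurable with $T$, or equivalently, if its tame universal cover is isomorphic to $\HH$.
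\end{definition}

For example, $\Omega_q=\proj^1_k-\proj^1(\F_q)$ is uniformizable, because $t\mapsto t^{q-1}$ is a tame cover $\Omega_q\to T$.

\subsection{Warning}
The choice of ground field matters. Let $K$ be an algebraically closed extension of $k$, and let $\lambda\in K-k$. Then $\proj^1_K-\{0,1,\lambda,\infty\}$ has no tame cover in common with $T_K$. Indeed, a tame cover of $T_K$ has the form $V_K$ with $V$ defined over $k$ \cite[Exp.~XIII]{SGA1}. A unit on $V_K$ is a constant times a unit on $V$. If $x$ and $1-x$ are nonconstant units on $V_K$, the linear relation between them therefore forces $x\in k(V)$, and $x$ cannot take the value $\lambda$ at a cusp.

\subsection{Linear spaces of units}
Let $X$ be a projective curve of genus $g$, with a model $X_0$ over $\F_Q$ and a point $\infty\in X_0(\F_Q)$. For an $\F_Q$-scheme $B$, let $\sigma$ be the endomorphism of $X_0\times B$ which is the identity on $X_0$ and the $Q$th power Frobenius on $B$. When $B=\operatorname{Spec}k$, pullback by $\sigma$ is a semilinear bijection on sections, and it preserves orders of vanishing at $\F_Q$-rational points.

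\begin{lemma}[Drinfeld]\label{drinfeld}
Let $\cL$ be a line bundle of degree $g$ on $X$, and let $\iota:\cL\to(\sigma^*\cL)(\infty)$ be a map whose zero divisor is a point $x\neq\infty$. Let $\kappa=(\sigma^*)^{-1}\circ\iota$, acting on $M=H^0(X-\infty,\cL)$. Then $h^0(\cL)=1$ and $h^1(\cL)=0$. If $\psi$ spans $H^0(\cL)$, then $\psi,\kappa\psi,\kappa^2\psi,\dots$ is a $k$-basis of $M$.
\end{lemma}

\begin{proof}
By Riemann--Roch, $\cL$ has a nonzero section. Let $\psi$ be any such section, and let $r\leq0$ be its pole order at $\infty$. Since $x\neq\infty$, the operator $\kappa$ raises the pole order at $\infty$ by exactly one. Thus $\psi,\dots,\kappa^n\psi$ are linearly independent in $H^0(\cL((n+r)\infty))$. For large $n$ this space has dimension $n+r+1$. Hence $r=0$, and these sections form a basis of $H^0(\cL(n\infty))$. Since no nonzero section of $\cL$ vanishes at $\infty$, we have $h^0(\cL)=1$, and so $h^1(\cL)=0$.
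\end{proof}

Letting $x$ vary produces an $\F_Q$-vector space of functions whose nonzero elements are all units:

\begin{proposition}\label{units}
Let $U$ be an affine curve, $\infty$ a cusp, and $S$ a nonempty set of other cusps. Suppose that $X=\overline U$ has a model over $\F_Q$ on which $\infty$ and the points of $S$ are rational. Then there are a tame cover $V\to U$ and functions $v_s$ on $V$, for $s\in S$, with the following properties.
\begin{enumerate}
\item[(a)] For each nonzero $c\in\F_Q^S$, the function $\ell_c=\sum c_sv_s$ is a unit on $V$.
\item[(b)] If $y$ lies above $s\in S$, then $\nu_y(v_{s'}/v_s)=1/(Q-1)$ for all $s'\neq s$.
\item[(c)] At each cusp above $\infty$, the ratios $\ell_c/\ell_{c'}$ take values in $\proj^1(\F_Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Lang map $\Pic^g(X_0)\to\Pic^0(X_0)$, given by $\cL\mapsto\sigma^*\cL\otimes\cL^{-1}$, is finite, \'etale and surjective \cite{La}. Let $Y_0\to X_0$ be its pullback along $x\mapsto\oh(x-\infty)$, and let $\Gamma\subset X_0\times Y_0$ be the graph. Because $X_0$ has a rational point, there is a corresponding line bundle $\cL$ on $X_0\times Y_0$. Zariski locally on $Y_0$, we have a map
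$$\iota:\cL\longrightarrow(\sigma^*\cL)(\infty)$$
with zero divisor $\Gamma$. It is unique up to a unit on the base. Choose local generators $\epsilon_s$ of $\cL|_{s\times Y_0}$, and write $\iota(\epsilon_s)=b_s\,\sigma^*\epsilon_s$. Then $b_s$ has simple zeros above $s$ and no other zeros. For a section $\psi$ of $\cL$, write $\psi|_s=\psi_s\epsilon_s$.

Let $Y$ be a connected component of $Y_0\otimes k$. Suppose that $y\in Y$ lies above a point $x\neq\infty$. By Lemma~\ref{drinfeld} and cohomology and base change, the direct image of $\cL$ is free of rank one near $y$, and a generator $\psi$ has nonzero restriction to the fiber over $y$. On that fiber, every $\varphi\in M$ satisfies
\begin{equation}\label{kappa}
\big((\kappa\varphi)_s\big)^Q=b_s\varphi_s .
\end{equation}
Choose $\mu_s$ with $\mu_s^{1-Q}=b_s$ in an algebraic closure of $k(Y)$, and extend the valuation at $y$ to this field. For $s\neq x$, the element $\mu_s$ is a unit.

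We claim that $\sum c_s\mu_s\psi_s$ is a unit for every nonzero $c\in\F_Q^{S}$ supported on $S-\{x\}$. Consider the linear form $\lambda(\varphi)=\sum c_s\mu_s(y)\varphi_s$ on $M$. It is nonzero, because $X-\infty$ is affine. By \eqref{kappa}, we have $\lambda(\kappa\varphi)^Q=\lambda(\varphi)$. If $\lambda$ killed $\psi$, it would kill every $\kappa^i\psi$, contradicting Lemma~\ref{drinfeld}. This proves the claim.

In particular, $\psi_s$ is a unit at $y$ for $s\neq x$. This is also true if $s=x$. In that case $b_s(y)=0$, so \eqref{kappa} shows that $\kappa^i\psi$ vanishes at $s$ for all $i\geq1$, and the remaining basis vector $\psi$ cannot vanish there.

Fix $s_0\in S$, and put
$$B_s=\frac{b_s\,\psi_s^{1-Q}}{b_{s_0}\psi_{s_0}^{1-Q}}\in k(Y)^\times .$$
This function does not depend on the choices of $\iota$, $\psi$ and the $\epsilon_s$. It has zeros and poles only above $S\cup\{\infty\}$. Choose $v_s$ with $v_s^{1-Q}=B_s$, taking $v_{s_0}=1$, and let $V$ be the normalization of $U$ in $k(Y)(v_s:s\in S)$. It is a tame cover of $U$. At a point of $\overline V$ not above $\infty$, we can choose the roots $\mu_s$ so that
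$$v_s=\mu_s\psi_s/(\mu_{s_0}\psi_{s_0}).$$
The claim now gives (a). Above $s$, we have $\nu(\mu_s)=-1/(Q-1)$, while the other $\mu_{s'}$ and all of the $\psi_{s'}$ are units. This gives (b).

A point of $Y_0$ above $\infty$ is fixed by Frobenius, so its completed local ring is $\F_Q[[t]]$. Choose $\iota$ and the $\epsilon_s$ over this ring. On the closed fiber, $\sigma$ is the identity and $\iota$ is a nonzero multiple of the inclusion $\cL\subset\cL(\infty)$. Thus all of the $b_s$ have the same nonzero residue. Computing $B_s$ with a section $\psi$ over $\F_Q((t))$, Hensel's lemma shows that $B_s$ is a $(Q-1)$st power in $\F_Q((t))$. Hence every $v_s$ lies in $\F_Q((t))$, which gives (c).
\end{proof}

\begin{corollary}\label{separate}
In the situation of Proposition~\ref{units}, let $c\in\F_Q^S$ be nonconstant. Then $\ell_c/\ell_{(1,\dots,1)}$ is a nonconstant map $V\to\Omega_Q$ which takes the value $c_s$ at every cusp above $s$. It is finite if $\partial U=S\cup\{\infty\}$.
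\end{corollary}

\begin{proof}
For $a\in\F_Q$, the vector $c-(a,\dots,a)$ is nonzero, so the map lands in $\Omega_Q$ by (a). Its values above $S$ are given by (b). If $\partial U=S\cup\{\infty\}$, then by (c) every cusp maps to a cusp, so the map is finite.
\end{proof}

\subsection{Units with prescribed values and small poles}
The units of Corollary~\ref{separate} may have poles of very high order at some of the cusps above $\infty$. A $q$th root would have the same values and smaller poles, but it is inseparable. The following cover is a tame substitute for it.

\begin{lemma}\label{root}
Let $q$ be a power of $Q$, and let $x$ be the coordinate on $\Omega_Q$. Each connected component of the curve
\begin{equation}\label{rooteq}
\phi^q-(x^{Q-1}-1)\,\phi=x
\end{equation}
over $\Omega_Q$ is a tame cover on which $\phi$ is a unit. Moreover, $\phi$ takes the value $\alpha$ at every cusp above $\alpha\in\F_Q^\times$, it is regular above $0$, and $\nu(\phi)\geq-(Q-1)/(q-1)$ above $\infty$.
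\end{lemma}

\begin{proof}
Put $a=x^{Q-1}-1$. Equation \eqref{rooteq} is monic in $\phi$, with derivative $-a$ and constant term $-x$. Thus it defines a finite \'etale cover of $\Omega_Q\cup\{0\}$, and $\phi$ is a unit above $\Omega_Q$. At each remaining cusp, we show that the equation splits over the tame local extension obtained by adjoining $\rho$ with $\rho^{q-1}=a$.

At $\infty$, put $\phi=\rho z$. The equation becomes $z^q-z=x/\rho^q$. The right side has valuation $q(Q-1)/(q-1)-1>0$, so the equation splits and its roots $z$ are integral. Hence $\nu(\phi)\geq\nu(\rho)=-(Q-1)/(q-1)$.

At $\alpha\in\F_Q^\times$, put $\phi=\alpha+\rho z$. Since $\alpha^q=\alpha$, the equation becomes
$$z^q-z=\frac{x-\alpha+\alpha a}{\rho^q}=\frac{(x-\alpha)^2+\alpha(x-\alpha)^Q}{x\rho^q}.$$
The right side has valuation $2-q/(q-1)>0$. Again the equation splits, with integral roots. As $\nu(\rho)>0$, the value of $\phi$ is $\alpha$.
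\end{proof}

Combining the two constructions, we can interpolate arbitrary values at the cost of arbitrarily small poles:

\begin{proposition}\label{approx}
Let $U$ be an affine curve, $S$ a proper subset of $\partial U$, $c:S\to k^\times$ a function, and $\varepsilon>0$. There is a unit $\phi$ on a tame cover of $U$ which takes the value $c_s$ at every cusp above $s\in S$, and which satisfies $\nu_y(\phi)\geq-\varepsilon$ at every cusp $y$.
\end{proposition}

\begin{proof}
If $c$ is constant, take $\phi$ constant. Otherwise, choose a cusp $\infty\notin S$, and choose $\F_Q$ large enough to define $\overline U$, its cusps, and the $c_s$. Corollary~\ref{separate} gives a tame cover $V\to U$ and a nonconstant map $x:V\to\Omega_Q$ with value $c_s$ above $s$. Choose $C>0$ such that $\nu_y(x)\geq-C$ at all cusps of $V$. Pull back the cover \eqref{rooteq} along $x$, and take a component. This is a tame cover of $U$. On it, $\phi$ is a unit with the required values, and $\nu_y(\phi)\geq-C(Q-1)/(q-1)$ everywhere. Now take $q$ large.
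\end{proof}

\section{Uniformization}

\begin{definition}
A \emph{logarithmic coordinate} on an affine curve $U$ is a tame function $u$ on $\overline U$ whose zeros, poles and ramification points are all cusps of $U$.
\end{definition}

Thus $u:U\to\G_m$ is \'etale. Note that $u$ remains a logarithmic coordinate on every nonempty open subset of $U$.

Suppose that $U$ is hyperbolic and has a logarithmic coordinate $u$. Let $S_0$ be the set of zeros and poles of $u$, and let $S_1=\partial U-S_0$. The set $S_0$ has at least two elements. The set $S_1$ is nonempty, since otherwise $du/u$ would have divisor $-\partial U$ and $U$ would not be hyperbolic. For $s\in S_1$, put
$$\tau_s=\frac{u}{u(s)}-1,\qquad m_s=\ord_s\tau_s .$$
The positive integer $m_s$ is prime to $p$.

\begin{definition}
A unit $W$ on a tame cover of $U$ is \emph{adapted to $u$} if
\begin{enumerate}
\item[(i)] $W\tau_s$ takes the value $-1$ at every cusp above $s\in S_1$, and
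\item[(ii)] $uW$ vanishes at every cusp above $S_0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{adapted}
Every logarithmic coordinate on an affine hyperbolic curve admits an adapted unit.
\end{proposition}

\begin{proof}
We arrange in turn the orders above $S_1$, the orders above $S_0$, and the leading coefficients.

Choose distinct $s_0,\infty\in S_0$, and apply Proposition~\ref{units} with $S=S_1\cup\{s_0\}$. On the resulting tame cover $V_1$, the unit
$$W_1=\prod_{s\in S_1}(v_s/v_{s_0})^{(Q-1)m_s}$$
has valuation $-m_s$ at every cusp above $s\in S_1$.

Let $\Sigma$ be the set of cusps of $V_1$ above $S_0$, and let $D$ be the part of $\dv(uW_1)$ supported on $\Sigma$. Since $uW_1$ has poles at all of the other cusps, $\deg D>0$. Consider the real divisors $E$ of degree zero supported on $\Sigma$. Those for which $D+E$ is strictly positive at every point of $\Sigma$ form a nonempty open set. The principal divisors supported on $\Sigma$ form a lattice of full rank in this real vector space, so their $\Z_{(p)}$-span is dense. We may therefore take $E=\frac1n\dv(h)$, with $p\nmid n$. Let $V_2$ be a tame cover obtained by adjoining $W_2=h^{1/n}$. Then $W_2$ has valuation zero above $S_1$, and there is $\varepsilon>0$ such that $\nu_y(uW_1W_2)>\varepsilon$ at all cusps above $S_0$.

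At a cusp $y$ of $V_2$ above $s\in S_1$, the function $-1/(W_1W_2\tau_s)$ has a value $c_y\in k^\times$. Apply Proposition~\ref{approx} to $V_2$, these values, and $\varepsilon$, obtaining a unit $W_3$. The bound $\nu(W_3)\geq-\varepsilon$ remains true when valuations are normalized with respect to $U$. Thus $W=W_1W_2W_3$ is adapted to $u$.
\end{proof}

An adapted unit makes the Artin--Schreier cover of the introduction split at every cusp:

\begin{proposition}\label{split}
Let $W$ be a unit adapted to $u$, on a tame cover $V\to U$. Let $q$ be sufficiently large, with $u(S_1)\subset\F_q$. Let $V'$ be any connected component of the cover of $V$ defined by
\begin{equation}\label{AS}
w^{q-1}=W,\qquad f^q-f=u\,w^q .
\end{equation}
Then $V'\to U$ and $f:V'\to\Omega_q$ are both tame covers. The poles of $f$ are exactly the cusps above $S_1$.
\end{proposition}

\begin{proof}
The first equation defines a tame cover, and the second a finite \'etale cover of it. Since $uw^q$ is a unit, $f$ maps $V'$ to $\Omega_q$. Since
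$$df=-w^q\,du$$
vanishes nowhere on $V'$, this map is \'etale. It remains to examine the cusps.

At a cusp of $V$ above $s\in S_1$, write $W\tau_s=-1+\eta$. Then $\nu(\eta)>0$, and $\eta$ does not depend on $q$. We have $\nu(w)=-m_s/(q-1)$, so $\nu(w\eta)>0$ for large $q$. Since $u(s)\in\F_q$,
$$uw^q=u(s)\,(w^q+wW\tau_s)=\big(u(s)w\big)^q-u(s)w+u(s)w\eta .$$
Putting $f=u(s)w+z$, the second equation becomes $z^q-z=u(s)w\eta$. It splits, with integral roots. Therefore $f$ has a pole, and $\nu(f)=-m_s/(q-1)$ is a unit of $\Z_{(p)}$.

At a cusp above $S_0$,
$$\nu(uw^q)=\nu(uW)+\frac{\nu(W)}{q-1},$$
which is positive for large $q$. The second equation again splits, and $f$ takes a value $a\in\F_q$. We have
$$\nu(f-a)=\nu(uw^q)=\nu(u)+q\,\nu(w).$$
This is a unit of $\Z_{(p)}$, because $\nu(u)$ is prime to $p$ and $\nu(w)\in\Z_{(p)}$.

As $V$ has finitely many cusps, any sufficiently large $q$ works at all of them. Thus $V'\to U$ is tame. Every cusp of $V'$ maps to a cusp of $\Omega_q$, so $f$ is finite. The ramification index of $f$ at a cusp $y$ is $e_y$ times the absolute value of the valuation just computed, so it is prime to $p$.
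\end{proof}

\begin{theorem}\label{criterion}
An affine hyperbolic curve over $k$ is uniformizable if and only if one of its tame covers has a logarithmic coordinate. In particular, every nonempty open subset of a uniformizable curve is uniformizable.
\end{theorem}

\begin{proof}
A tame cover of a hyperbolic curve is hyperbolic. If it has a logarithmic coordinate, then it is commensurable with some $\Omega_q$, by Propositions~\ref{adapted} and~\ref{split}. Conversely, a tame cover $V\to T$ is itself a logarithmic coordinate on $V$. The last assertion follows by restricting the coordinate.
\end{proof}

We now apply the criterion.

\subsection{Curves of genus at most one}

\begin{corollary}\label{genusone}
Every affine hyperbolic curve of genus at most one over $k$ is uniformizable.
\end{corollary}

\begin{proof}
In genus zero, the curve is an open subset of $T$. In genus one, choose a cusp as the origin, and write $\overline U$ as $y^2=x(x-1)(x-\lambda)$. The preimage of $U$ under multiplication by $2$ is a tame cover whose cusps include the points of order dividing $2$. The function $x$ is a logarithmic coordinate on it.
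\end{proof}

\subsection{Curves of arbitrary genus}

\begin{lemma}\label{tamefunction}
Let $X$ be a projective curve of genus $g$, let $P$ be a nonempty reduced divisor on $X$, and let $n\geq2g+2$ be prime to $p$. There is a tame function on $X$ with polar divisor $nP$.
\end{lemma}

\begin{proof}
A general $h\in H^0(X,\oh(nP))$ has polar divisor exactly $nP$. For $x\notin P$, Riemann--Roch shows that $H^0(X,\oh(nP))\to\oh_x/\mathfrak m_x^3$ is surjective. The condition $h-h(x)\in\mathfrak m_x^3$ therefore has codimension two. As $x$ varies in a curve, a general $h$ satisfies this condition for no $x$. Its ramification indices are then $1$, $2$ or $n$.
\end{proof}

\begin{theorem}\label{small}
Every projective curve $X$ of genus $g$ over $k$ contains a set $R$ of $6g+6$ points such that every nonempty open subset of $X-R$ is uniformizable. Thus any two such open subsets, of any two curves, have a common tame cover.
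\end{theorem}

\begin{proof}
Choose $n\in\{2g+2,2g+3\}$ prime to $p$, and a tame function $u$ with a single pole, of order $n$. Then $u$ has at most $2g+3$ zeros, and $du$ has at most $2g+n-1\leq4g+2$ zeros. Let $R$ be a set of $6g+6$ points containing these zeros and the pole. Then $X-R$ is hyperbolic, and $u$ is a logarithmic coordinate on it. Apply Theorem~\ref{criterion}.
\end{proof}

\subsection{Examples}
Particular curves require fewer punctures. On a hyperelliptic curve, we may take $R$ to be the set of $2g+2$ Weierstrass points. On the Fermat curve $x^n+y^n=z^n$, with $p\nmid n$, we may take the $3n$ points where $xyz=0$. In each case, any finite set of further points may be removed, with no requirement that it be stable under the automorphisms of the curve.

\section{The geometry of the uniformizing curve}

\subsection{Homogeneity}
A tame cover mapping to $T$ in two ways gives automorphisms of $\HH$. There is enough freedom in the choice of an adapted unit to move any point to any other.

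\begin{theorem}\label{homogeneous}
The group $\Aut_k(\HH)$ acts transitively on the closed points of $\HH$. Equivalently, any two pointed uniformizable curves have a common pointed tame cover.
\end{theorem}

We use the following consequence of the Weil bound.

\begin{lemma}\label{weil}
Let $\zeta,\lambda\in k^\times$, with $\zeta\neq1$. There are $b,b'\in k^\times-\{1\}$ such that $\zeta$ is a power of each of them, and $(1-b)/(1-b')=\lambda$.
\end{lemma}

\begin{proof}
If $\lambda=1$, take $b=b'=\zeta$. Otherwise, let $d>1$ be the order of $\zeta$. Let $\F_Q$ contain $\zeta$ and $\lambda$, and let $\gamma$ generate $\F_Q^\times$. The plane curve
$$\gamma x^d-\lambda\gamma y^d=(1-\lambda)z^d$$
is smooth, so it has at least $Q+1-(d-1)(d-2)\sqrt Q$ rational points. At most $3d$ of them satisfy $xyz=0$. For large $Q$, there is thus a rational point $(x:y:1)$ with $xy\neq0$. Put $b=\gamma x^d$ and $b'=\gamma y^d$. Then $1-b=\lambda(1-b')$. Each of $b$ and $b'$ is a power of $\gamma$ with exponent prime to $d$, so its order is divisible by $d$.
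\end{proof}

\begin{proof} \emph{(of Theorem~\ref{homogeneous})}
Deck transformations act transitively on the fibers of $\HH\to T$. It therefore suffices to find a common pointed tame cover of $(T,a_1)$ and $(T,a_2)$, for any $a_1,a_2\in T(k)$. For each $q$, fix $t_q\in\Omega_q(k)$ with $t_q^q-t_q=1$. We show that $(T,a)$ and $(\Omega_q,t_q)$ have a common pointed tame cover whenever $q$ is sufficiently large and $a\in\F_q$. Using the same $q$ for $a_1$ and $a_2$ then proves the theorem.

The standard coordinate $x$ is a logarithmic coordinate on $T$, with $S_1=\{1\}$. Choose an adapted unit $W$ on a tame cover $V$, and a point $a'\in V$ above $a$. Apply Lemma~\ref{weil} with $\zeta=1-a$ and $\lambda=W(a')^{-1}$, and choose $r\geq0$ with $(1-b')^{r}=(1-b')^{-1}$. The orders of $b$ and $b'$ are prime to $p$, so there are arbitrarily large $N$ and $N'$, prime to $p$, such that $b^N=b'^{N'}=1-a$. Consider the cover of $V$ given by
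$$\beta^N=\beta'^{N'}=1-x,$$
and take the component containing the point $a''=(a',b,b')$. It is a tame cover. The function
$$\phi=(1-\beta)(1-\beta')^r$$
is a unit on it, since $1-\beta$ and $1-\beta'$ divide $x$. It has the value $1$ at the cusps above $1$, and valuation at least $-1/N-r/N'$ at every cusp. For large $N$ and $N'$, the unit $W\phi$ is therefore adapted to $x$. By construction, $(W\phi)(a'')=1$.

Form the cover \eqref{AS} using $W\phi$. Since $a\in\F_q^\times$, it has a point above $a''$ with $w=a^{-1}$ and $f=t_q$. By Proposition~\ref{split}, the component through this point is the required pointed cover.
\end{proof}

\subsection{Finite correspondences between arbitrary affine curves}
Every affine curve is a finite image of a uniformizable one, without the removal of any further points:

\begin{proposition}\label{dominate}
For every affine curve $U$ over $k$, there are a uniformizable curve $Z$ and a finite morphism $Z\to U$.
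\end{proposition}

\begin{proof}
By Lemma~\ref{tamefunction}, there is a tame function $h$ on $\overline U$ whose poles are exactly the cusps. Let $X\to\overline U$ be the smooth projective curve obtained by adjoining a solution of $u+u^{-1}=h$. The map $u:X\to\proj^1$ is a component of a normalized base change of $h$, so it is tame. Its set $S_0$ of zeros and poles is the preimage of $\partial U$. Choose a nonempty finite set $S_1\subset X-S_0$ containing the remaining ramification points of $u$. Then $X-S_0-S_1$ is hyperbolic, with logarithmic coordinate $u$.

Propositions~\ref{adapted} and~\ref{split} give a finite map $\overline{V'}\to X$ and a tame function $f$ on $\overline{V'}$, branched only over $\proj^1(\F_q)$, such that $f^{-1}(\F_q)$ is the preimage of $\partial U$. Let $e$ be the least common multiple of the orders of the poles of $f$. It is prime to $p$. Let $\overline Z\to\overline{V'}$ be obtained by adjoining $t=f^{1/e}$, and let $Z\subset\overline Z$ be the preimage of $U$. Then $Z\to U$ is finite.

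The map $t:\overline Z\to\proj^1$ is tame, and it is unramified over $\infty$ by Abhyankar's lemma. Hence $Z$ is a tame cover of
$$\proj^1-\{t:\ t^e\in\F_q\}.$$
This curve has genus zero and at least three cusps, so it is uniformizable by Corollary~\ref{genusone}.
\end{proof}

\begin{theorem}\label{domination}
Let $U$ and $U'$ be affine curves over $k$, with $U$ hyperbolic. There are a tame cover $V\to U$ and a finite morphism $V\to U'$.
\end{theorem}

\begin{proof}
We may assume that $U$ has at least three cusps: in positive genus, pass to an \'etale cover of $\overline U$ of degree at least three. Corollary~\ref{separate}, applied with $S\cup\{\infty\}=\partial U$, gives a tame cover $V_1\to U$ and a finite map $V_1\to\Omega_Q$. By Proposition~\ref{dominate}, some tame cover $V_2$ of $\Omega_Q$ is finite over $U'$. Take $V$ to be a component of $V_1\times_{\Omega_Q}V_2$.
\end{proof}

\subsection{Fundamental groups}
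The tame fundamental groups of any two uniformizable curves have isomorphic open subgroups. This should be compared with Tamagawa's theorem that a hyperbolic curve of genus zero over $k$ is determined, as a scheme, by its tame fundamental group \cite{Ta2}. By Theorem~\ref{small}, knowing this group only up to passage to open subgroups does not determine the genus, and for sufficiently small open subsets it gives no information about the curve at all.

\subsection{The remaining curves}\label{remaining}
We do not know whether every affine hyperbolic curve over $k$ is uniformizable. Theorem~\ref{domination} shows that its tame universal cover admits surjective integral morphisms both to and from $\HH$. Theorem~\ref{criterion} reduces the question to curves with a single cusp and genus at least two. For these, one must find a tame function on a tame cover whose zeros, poles and ramification points all lie above that cusp. In genus one, multiplication by $2$ supplies such a cover. We ask what should replace it in higher genus. The projective case needs a further idea, since our use of units requires at least one cusp.

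\end{document}
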